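# The horizontal Michael–Simon inequality in Carnot groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a scale-invariant Michael–Simon inequality for hypersurfaces of a Carnot group of any step. It uses only the horizontal tangential gradient, the horizontal boundary measure and the horizontal first variation, and its constant depends only on the group. It holds if and only if the group has no quotient isomorphic to the first Heisenberg group. A version with vertical terms holds in every Carnot group. We also show that in $\mathbb H^n$, $n\ge2$, the first variation cannot be replaced by the mean curvature alone.

## 1. Introduction

Let $\mathbb G$ be a Carnot group with Lie algebra $\mathfrak g=V_1\oplus\dots\oplus V_k$ and homogeneous dimension $Q\ge3$. Put $D=Q-1$ and $h=\dim V_1$. Fix a left-invariant Riemannian metric making the layers orthogonal, and identify all tangent spaces with $\mathfrak g$.

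A *hypersurface* $S$ is compact, oriented, embedded and $C^2$, with possibly empty $C^1$ boundary. Let $N=\sum N_j$ be its unit normal and $\eta=\sum\eta_j$ its outer conormal, with $N_j,\eta_j\in V_j$. Let $A$ and $A'$ be the Riemannian measures of $S$ and $\partial S$. The characteristic set is $\Sigma=\{N_1=0\}$, and the horizontal perimeter is $\sigma=|N_1|A$. Off $\Sigma$ put
$$
\nu=\frac{N_1}{|N_1|},\quad \varpi_j=\frac{N_j}{|N_1|},\quad P=I_{V_1}-\nu\otimes\nu,\quad \nabla_Sf=P\nabla_Hf,\quad H=\operatorname{div}_H\nu,
$$
with $\varpi_{k+1}=0$. Define $b\in V_1$, and measures $\tau_j$ on $\partial S\setminus\Sigma$, by
$$
\langle b,X\rangle=\langle\varpi_2,[X,\nu]\rangle\quad(X\in V_1),\qquad 
\tau_j=\big|\,|N_1|\eta_j-\langle\eta,\nu\rangle N_j\big|\,A'.
$$
In the notation of [M1], $b=\pm C_H\nu_H$ and $\tau_1=\sigma_H^{n-2}$. The vector $H\nu-b$ is the one appearing in horizontal integration by parts (Section 2). We call it the horizontal first variation.

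### Previous results

The Euclidean inequality is due to Allard [A] and Michael–Simon [MS]. The main theorem of Montefalcone [M1] asserts that
$$
\sigma(S)^{\frac{D-1}{D}}\le C\Big(\int_S|H|\,d\sigma+\tau_1(\partial S)+\sum_{j\ge2}(\operatorname{diam}S)^{j-1}\Big[\int_S|H||\varpi_j|\,d\sigma+\mathcal B_j\Big]\Big).\tag{1}
$$
Here the $\mathcal B_j\le A'(\partial S)$ are integrals of vertical components of $\eta$. The purely horizontal Sobolev inequalities in [M1] have constants depending on $S$. The later version [M2] asserts
$$
\sigma(S)^{\frac{D-1}{D}}\le C\Big(\int_S|H|\,d\sigma+\tau_1(\partial S)+\sum_{j\ge2}\sigma(S)^{\frac{j-1}{D}}\mathcal B_j'\Big)\tag{2}
$$
when $H\in L^1(A)$, again with $\mathcal B_j'\le A'(\partial S)$. Montefalcone also proved the linear inequality [M1, M3]
$$
(h-1)\,\sigma(S)\le \operatorname{rad}(S)\Big(\int_S(|H|+|b|)\,d\sigma+\tau_1(\partial S)\Big),\tag{3}
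$$
where $\operatorname{rad}(S)$ is the circumradius.

Fogagnolo, Pinamonti and Verzellesi [FPV] recently found closed surfaces in $\mathbb H^1$ with $\sigma(S)^{-2/3}\int|H|\,d\sigma\to0$, so (2) fails in $\mathbb H^1$. The monotonicity formula behind the classical proof is known for graphical strips in $\mathbb H^1$ [DGN], but is not available in general; see [GV].

### New results

**Theorem A.** *The following are equivalent.*

1. *$[W,W]=V_2$ for every hyperplane $W\subset V_1$.*
2. *No graded quotient of $\mathbb G$ is isomorphic to $\mathbb H^1$.*
3. *There is $C=C(\mathbb G)$ such that, for every hypersurface $S$ and every Lipschitz function $f$ on $S$,*
$$
\|f\|_{L^{\frac{Q-1}{Q-2}}(\sigma)}\le C\Big(\int_S\big(|\nabla_Sf|+(|H|+|b|)|f|\big)\,d\sigma+\int_{\partial S}|f|\,d\tau_1\Big).\tag{4}
$$

Groups satisfying condition 1 are called *plentiful* in step two [PSV] and *hypergenerated* in general [LNPV]. They include $\mathbb R^n$ and all $\mathbb H^n$ with $n\ge2$.

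Taking $f=1$ gives (3) with the circumradius replaced by $C\sigma(S)^{1/D}$. Compared with (1), the diameter, the products $|H||\varpi_j|$ and all vertical boundary terms disappear, at the price of the term $|b|$. Nothing is assumed about $\Sigma$.

**Theorem B.** *Let $\mathbb G$ be any Carnot group. Suppose that $\Sigma$ has zero Riemannian Hausdorff measure in dimension $\dim\mathbb G-2$. Then, with $R=\sigma(S)^{1/D}$,*
$$
\sigma(S)^{\frac{D-1}{D}}\le C(\mathbb G)\sum_{j=1}^kR^{j-1}\Big(\int_S\big(|H||\varpi_j|+|\varpi_{j+1}|\big)\,d\sigma+\tau_j(\partial S)\Big).
$$

The next theorem shows that $|b|$ cannot be dropped from (4), and that (2) is false in every Heisenberg group.

**Theorem C.** *Let $n\ge2$. Every smooth closed hypersurface $S\subset\mathbb H^n$ is a Hausdorff limit of smooth embedded hypersurfaces $S_i$, diffeomorphic to $S$, with*
$$\sigma(S_i)\to\sigma(S),\qquad \int_{S_i}|H|\,d\sigma\to0 .$$

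**Proposition D.** *In $\mathbb H^1$, inequality (1) is false, even for smooth annuli with $H=0$. The hypothesis on $\Sigma$ in Theorem B cannot be omitted.*

Thus (1) needs correction as well as improvement. We do not decide whether (1), as written, holds in $\mathbb H^n$ for $n\ge2$, and we do not seek sharp constants.

**Method.** We replace pointwise monotonicity by almost-monotonicity of the *average of the logarithm* of the density ratio. In a hypergenerated group, the error at each scale is quadratic in the oscillation of $P$. A square function estimate then sums the errors over all scales. An entropy is also used in [DGPR] to prove the anisotropic Euclidean Michael–Simon inequality; see [DP, FT] for other work on that problem.

## 2. Preliminaries

Until Section 6, constants depend only on $\mathbb G$ with its metric, unless stated otherwise. We write $\|\lambda\|$ for the mass of a measure.

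Let $(X_m)$ be an orthonormal basis of left-invariant fields with $X_m\in V_{d_m}$. On fields and coordinates, the indices $i,j,l$ are horizontal and $\alpha,\alpha'$ are vertical ($d_\alpha\ge2$). We use exponential coordinates $w=(z,t)$, with $z\in V_1$, and the Euclidean norm $\|w\|$. Balls refer to the Carnot–Carathéodory distance $d$. We put $|w|=d(0,w)$ and denote dilations by $\delta_r$.

Let $\tilde X_m$ be the right-invariant fields. The frames $(\partial_m)$, $(X_m)$, $(\tilde X_m)$ are divergence free, and they are related by unipotent polynomial matrices. If $(E_m)$ and $(E'_m)$ are any two of them, computing $\operatorname{div}(GE_m)$ gives
$$
E_mG=E_m'G+\sum_{d_{m'}>d_m}E'_{m'}(p_{mm'}G),\tag{5}
$$
where $p_{mm'}$ is a homogeneous polynomial of degree $d_{m'}-d_m$.

The first part of the next lemma is the horizontal integration by parts of [M1]. We include a proof that covers characteristic points.

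**Lemma 1.** *Let $f\ge0$ be Lipschitz on $S$. Put $\mu=f\sigma$ and $\lambda=(|\nabla_Sf|+(|H|+|b|)f)\sigma+f\tau_1$. Then $\lambda$ is finite and*
$$
\Big|\int P\nabla_Hg\,d\mu\Big|\le\int|g|\,d\lambda\qquad(g\in C^\infty(\mathbb G)).\tag{6}
$$
*Suppose the hypothesis of Theorem B holds and its right side is finite. Then $\mu=\sigma$ also satisfies*
$$
\Big|\int X_\alpha g\,d\mu\Big|\le\int|g|\,d\lambda_\alpha+\int|\nabla_Hg|\,d\lambda_\alpha',\tag{7}
$$
*where, for $j=d_\alpha$, $\lambda_\alpha=C(|H||\varpi_j|+|\varpi_{j+1}|)\sigma+\tau_j$ and $\lambda'_\alpha=|\varpi_j|\sigma$.*

*Proof.* For $X\in\mathfrak g$, the field $\xi_X=|N_1|X-\langle N,X\rangle\nu$ is tangent to $S\setminus\Sigma$. Let $\varrho$ be a local defining function, and extend $\nu$ as $\nabla_H\varrho/|\nabla_H\varrho|$. The field $|\nabla_H\varrho|X-(X\varrho)\nu$ is tangent to the level sets of $\varrho$. Its divergence is $\sum_j\nu_j[X,X_j]\varrho-HX\varrho$. By the coarea formula,
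$$\operatorname{div}_S\xi_X=\langle N,[X,\nu]\rangle-H\langle N,X\rangle .$$

If $X\in V_1$, then $\xi_X=|N_1|PX$. Extended by zero on $\Sigma$, this field is Lipschitz, and its derivative vanishes almost everywhere on $\Sigma$. In particular $H\in L^1(\sigma)$. The divergence theorem for $fg\xi_X$ gives
$$\int fP\nabla_Hg\,d\sigma=\int g\big(f(H\nu-b)-\nabla_Sf\big)\,d\sigma+\int_{\partial S}fg|N_1|P\eta_1\,dA',$$
which proves (6).

Under the hypothesis of Theorem B, cover $\Sigma$ by finitely many Riemannian balls with $\sum r_i^{\dim\mathbb G-2}<\epsilon$. This yields Lipschitz cutoffs $0\le\theta_\epsilon\le1$ that vanish near $\Sigma$, tend to $1$ off $\Sigma$, and satisfy $\int_S|\nabla\theta_\epsilon|\,dA\to0$. Apply the divergence theorem to $\theta_\epsilon g\xi_{X_\alpha}$. Since $\xi_{X_\alpha}$ is bounded, (7) follows in the limit. ∎

## 3. An entropy inequality

In Sections 3 and 4, $\mu$ is any compactly supported measure of mass $M\in(0,\infty)$. Also $\nu$ is any Borel unit horizontal field, $P=I-\nu\otimes\nu$, and (6) holds with a finite measure $\lambda$. We consider two cases.

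* **Case I.** $\mathbb G$ is hypergenerated. Put $\mathcal V(r)=r\|\lambda\|$.
* **Case II.** $\mathbb G$ is arbitrary and (7) holds with finite measures. Put $\mathcal V(r)=r\|\lambda\|+\sum_\alpha\big(r^{d_\alpha}\|\lambda_\alpha\|+r^{d_\alpha-1}\|\lambda_\alpha'\|\big)$.

Fix $\phi(w)=\zeta(\|w\|^2)$ supported in $B(0,1)$, where $\zeta\ge0$ is smooth, nonincreasing and equal to $1$ near $0$. For a kernel $G$ write
$$G_r=G\circ\delta_{1/r},\qquad (G\star F)(y)=\int G(y^{-1}x)F(x)\,d\mu(x).$$
With $L=Q+k$, set
$$
\Phi=\int_1^\infty\phi_s\,\frac{ds}{s^{L+1}},\quad u_r=\phi_r\star1,\quad U_r=\Phi_r\star1,\quad q_r=\frac{u_r}{U_r},\quad \Theta_r=\frac{U_r}{r^{D}}.
$$

**Proposition 2.** *In both cases, for $0<\rho<R$,*
$$\int\log\Theta_\rho\,d\mu\le M\log(CMR^{-D})+C\,\mathcal V(R).$$

The kernel $\Phi$ is smooth and positive, and it is homogeneous of degree $-L$ outside $B(0,1)$. Hence $\Phi\approx(1+|w|)^{-L}$, and
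$$
U_r(y')\approx U_r(y)\ \text{ if }d(y,y')\le2r,\qquad \mu(B(y,2r))\lesssim U_r(y).\tag{8}
$$
For $s\ge Q+1$ and any $r$-separated set $\mathcal O$,
$$
\sum_{o\in\mathcal O}\Big(1+\frac{d(o,x)}r\Big)^{-s}\le C,\qquad \int\Big(1+\frac{d(y,x)}r\Big)^{-s}\frac{d\mu(y)}{U_r(y)}\le C.\tag{9}
$$
The first bound is volume counting. The second follows from the first and (8), by covering $\mathbb G$ with the balls of an $r$-net.

Since $u_r$ increases with $r$, we have $0\le q_r\le L$. Put $\Omega_r=\{q_r>1/2\}$. This is a bounded open set, on which $U_r(y)\le2\mu(B(y,r))$.

### A square function estimate

For a pair $B=(o,r)$ with $o\in\Omega_r$, put
$$e_B(x)=\Big(1+\frac{d(o,x)}r\Big)^{-1},\qquad U_B=U_r(o),\qquad a_B=\frac{(\phi_r\star P)(o)}{u_r(o)},$$
$$\gamma_B=\sup\Big\{\Big|\int g\,(P-a_B)\,d\mu\Big|:\ g\in C^1(\mathbb G),\ |g|+r|\nabla_Hg|\le e_B^{L+1}\Big\}.$$
Clearly $\gamma_B\lesssim U_B$.

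**Lemma 3.** *For $j\ge0$ let $r_j=2^{-j}r_0$, and let $\mathcal O_j\subset\Omega_{r_j}$ be $r_j$-separated. Summing over all $B=(o,r_j)$ with $o\in\mathcal O_j$, we have $\sum_B\gamma_B^2/U_B\lesssim M$.*

*Proof.* We use a standard almost-orthogonality argument. Choose $g_B$ attaining half the supremum, and set
$$\psi_B=g_B-\frac{\int g_B\,d\mu}{u_r(o)}\,\phi_r(o^{-1}\,\cdot).$$
The coefficient is bounded because $o\in\Omega_r$. Thus
$$|\psi_B|+r|\nabla_H\psi_B|\lesssim e_B^{L+1},\qquad\int\psi_B\,d\mu=0,\qquad\Big|\int\psi_BP\,d\mu\Big|\ge\gamma_B/2.$$
Let $B'=(o',r')$ with $r'\le r$. Then
$$|\psi_B(x)-\psi_B(o')|\lesssim\frac{d(x,o')}{r}\big(e_B(x)^L+e_B(o')^L\big).$$
This follows by integrating along a geodesic if $d(x,o')\le r$, and from the size bound otherwise. Now use $\int\psi_{B'}\,d\mu=0$ and $d(x,o')e_{B'}(x)\le r'$ to get
$$
\Big|\int\psi_B\psi_{B'}\,d\mu\Big|\lesssim\frac{r'}r\big(I_{BB'}+e_B(o')^LU_{B'}\big)\lesssim\frac{r'}rI_{BB'},\qquad I_{BB'}:=\int e_B^Le_{B'}^L\,d\mu .
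$$
The last step uses $U_{B'}\le2\mu(B(o',r'))$.

By (9), the sum of $I_{BB'}$ over all $B'$ of any one radius is $\lesssim U_B$. Using $2|c_Bc_{B'}|\le c_B^2+c_{B'}^2$, we obtain
$$\Big\|\sum c_B\psi_B\Big\|_{L^2(\mu)}^2\lesssim\sum c_B^2U_B$$
for all finite sums. By duality, $\sum_B|\int\psi_BF\,d\mu|^2/U_B\lesssim\|F\|^2_{L^2(\mu)}$. Apply this to the entries of $P$. ∎

### Reduction to one scale

Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Define the continuous function
$$J(r)=\int\chi(q_r)\;r\partial_r\log(r^{-D}u_r)\,d\mu,$$
where the integrand is zero when $q_r\le1$. Section 4 proves the following estimate.

**Lemma 4.** *If $\mathcal O$ is a maximal $r$-separated subset of $\Omega_r$, then*
$$J(r)\ge-C\mathcal V(r)-C\sum_{o\in\mathcal O}\gamma_{(o,r)}^2/U_r(o).$$

*Proof of Proposition 2, given Lemma 4.* Since $U_r=r^L\int_r^\infty u_ss^{-L-1}ds$, we have $r\partial_r\log\Theta_r=k+1-q_r$. Put
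$$\Lambda_r=\log\Theta_r+\int_0^{q_r}\chi(s)\,\frac{ds}s .$$
As $q_r=r^{-D}u_r/\Theta_r$,
$$r\partial_r\Lambda_r=(1-\chi(q_r))(k+1-q_r)+\chi(q_r)\,r\partial_r\log(r^{-D}u_r).$$
The first term is nonnegative, so $r\partial_r\int\Lambda_r\,d\mu\ge J(r)$.

By Lemmas 3 and 4, the negative part of $J$ satisfies $\sum_{j\ge0}J^-(2^{-j}r_0)\lesssim M+\mathcal V(r_0)$. Integrating over $r_0\in[R/2,R]$ gives
$$\int_0^RJ^-(r)\,\frac{dr}r\lesssim M+\mathcal V(R).$$
The proposition follows, because $0\le\Lambda_r-\log\Theta_r\le\log L$ and $\Theta_R\le MR^{-D}$. ∎

## 4. Proof of Lemma 4

Pushing forward by $\delta_{1/r}$ preserves the hypotheses, with $\lambda,\lambda_\alpha,\lambda'_\alpha$ multiplied by $r,r^{d_\alpha},r^{d_\alpha-1}$. So we assume $r=1$ and drop the subscript $r$. We shall repeatedly use
$$X_m(G\star F)=-(\tilde X_mG)\star F.$$

Let $\mathcal K_s$ be the class of smooth kernels $G$ such that $|\mathcal DG|\le C_{\mathcal D}(1+|w|)^{-s-j}$ whenever $\mathcal D$ is a differential operator with polynomial coefficients that lowers homogeneous degree by $j\in\mathbb Z$. Then $\Phi\in\mathcal K_L$, and $C_c^\infty\subset\mathcal K_s$ for all $s$. Estimates involving such a $G$ depend linearly on finitely many of the constants $C_{\mathcal D}$. If $G\in\mathcal K_L$ and $|F|\le1$, then $G\star F$ and all its left-invariant derivatives are $O(U)$.

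### 4.1. The radial identity

Write $X_j=\partial_j+\sum_\alpha p_{j\alpha}\partial_\alpha$. The polynomial $p_{j\alpha}$ does not depend on $t_\alpha$, and it equals $\frac12[z,X_j]_\alpha$ when $d_\alpha=2$. Let $Z=\sum d_mw_m\partial_m$. For a fixed $P=I-\nu\otimes\nu$,
$$D\phi+Z\phi=(h-1)\phi+2\|z\|^2\zeta'+\sum_\alpha\partial_\alpha(d_\alpha t_\alpha\phi),$$
$$\sum_{i,j}P_{ij}X_j(z_i\phi)=(h-1)\phi+2\langle z,Pz\rangle\zeta'+\sum_{\alpha,j}\partial_\alpha\big((Pz)_jp_{j\alpha}\phi\big).$$
Subtracting and using (5), we obtain
$$
D\phi+Z\phi=\sum_{i,j}P_{ij}X_j(z_i\phi)+2\langle z,\nu\rangle^2\zeta'+\sum_\alpha\tilde X_\alpha G_\alpha^P .\tag{10}
$$
Here $G^P_\alpha\in C_c^\infty$ depends affinely on the matrix $P$, and
$$
G_\alpha^P=\big(2t_\alpha-\tfrac12[z,Pz]_\alpha\big)\phi\qquad\text{if }d_\alpha=2.\tag{11}
$$

Put $v_\alpha(y)=\int G_\alpha^{P(x)}(y^{-1}x)\,d\mu(x)$. At $r=1$ we have $r\partial_r(r^{-D}u_r)=-(D\phi+Z\phi)\star1$. By (10), (6) and $\zeta'\le0$, this is at least
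$$-C\lambda(B(y,1))+\sum_\alpha X_\alpha v_\alpha(y).$$
Since $\chi(q)/u\le1/U$, (9) yields
$$
J(1)\ge-C\|\lambda\|+\sum_\alpha T_\alpha,\qquad T_\alpha=\int\frac{\chi(q)}u\,X_\alpha v_\alpha\,d\mu .\tag{12}
$$
It remains to bound the $T_\alpha$.

### 4.2. Case II

The function $g=\chi(q)v_\alpha/u$ is smooth, with $|g|+|\nabla_Hg|\le C$. Hence (7) gives
$$|T_\alpha|\lesssim\mathcal V(1)+\int\frac{|X_\alpha u|+|X_\alpha U|}{U}\,d\mu .$$
For $G\in\{\phi,\Phi\}$, (5) gives $\tilde X_\alpha G=\sum_{\alpha'}X_{\alpha'}G_{\alpha'}$ with $G_{\alpha'}\in\mathcal K_{L-k+2}=\mathcal K_{Q+2}$. By (7) again,
$$|X_\alpha(G\star1)(y)|\lesssim\sum_{\alpha'}\int(1+d(y,x))^{-Q-2}\,d(\lambda_{\alpha'}+\lambda'_{\alpha'})(x).$$
Now (9) gives $|T_\alpha|\lesssim\mathcal V(1)$. This proves Lemma 4 in Case II.

### 4.3. Case I

**Step 1: algebra.** Let $W\subset V_1$ be a hyperplane, so $V_2=[W,W]$. We claim that $V_{j+1}=[W,V_j]$ for $j\ge2$. Inductively $V_j=[W,V_{j-1}]$, so the Jacobi identity gives
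$$V_{j+1}=[V_1,[W,V_{j-1}]]\subset[V_2,V_{j-1}]+[W,V_j].$$
It also gives $[V_2,V_{j-1}]=[[W,W],V_{j-1}]\subset[W,V_j]$, which proves the claim.

Let $\mathcal A$ be the compact convex set of symmetric $h\times h$ matrices $a$ with $0\le a\le I$ and $\operatorname{tr}a=h-1$. It contains every $P$, and the range of each $a\in\mathcal A$ contains a hyperplane. Put $X_i^a=\sum_ja_{ij}X_j$. A smooth family of surjective linear maps has a smooth right inverse. Hence there are coefficients, smooth near $\mathcal A$, such that
$$
X_\alpha=\sum_{i,l}c^\alpha_{il}(a)[X^a_i,X^a_l]\ \ (d_\alpha=2),\qquad
X_\alpha=\sum_{i,\ d_{\alpha'}=d_\alpha-1}c^\alpha_{i\alpha'}(a)[X^a_i,X_{\alpha'}]\ \ (d_\alpha\ge3).\tag{13}
$$
Iterating and expanding the brackets gives
$$
X_\alpha=\sum_iX_i^a\mathcal D_i=\sum_i\mathcal D_i'X_i^a .\tag{14}
$$
The operators $\mathcal D_i,\mathcal D'_i$ are left-invariant and homogeneous of degree $d_\alpha-1$. Their coefficients are bounded uniformly in $a\in\mathcal A$.

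**Step 2: local estimates.** For $o\in\mathcal O$, write $a_o,\gamma_o,U_o,e_o$ for the quantities attached to $(o,1)$. Put
$$B_o=B(o,2),\quad X^o_i=X_i^{a_o},\quad \lambda_o=\int e_o^L\,d\lambda,\quad \beta_o=\min\Big(1,\frac{\gamma_o+\lambda_o}{U_o}\Big),\quad \mathcal E=\sum_o\beta_o^2U_o .$$
We have $\beta_o^2U_o\le2\gamma_o^2/U_o+2\lambda_o$, and $\sum\lambda_o\lesssim\|\lambda\|$ by (9). So by (12) it suffices to prove
$$|T_\alpha|\lesssim\mathcal E.\tag{15}$$

Let $X^I$ denote any product, possibly empty, of the fields $X_m$. The following estimates hold on $B_o$:
$$|X^I(G\star(P-a_o))|\lesssim\beta_oU_o\qquad(G\in\mathcal K_{L+1}),\tag{16}$$
$$|(X^o_iG)\star1|\lesssim\beta_oU_o\qquad(G\in\mathcal K_L),\tag{17}$$
$$|X^IX^o_i(G\star1)|\lesssim\beta_oU_o\qquad(G\in\mathcal K_L).\tag{18}$$

Estimate (16) follows from the definition of $\gamma_o$ and from $\gamma_o\lesssim U_o$.

For (17), replace $a_o$ by $P$ at a cost $O(\gamma_o)$, and then use (6). This gives the bound $O(\gamma_o+\lambda_o)$. The bound $O(U_o)$ is trivial.

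For (18), formulas (5) and (14) give $\sum_j(a_o)_{ij}\tilde X_jG=\sum_lX_l^oG_l$, with $G_l$ bounded in $\mathcal K_L$. Further derivatives in $y$ act on the kernel as right-invariant fields, which commute with $X^o_l$. So (17) applies.

**Step 3: small and flat functions.** The constants $C_I$ below depend only on $\mathbb G$ and $I$. Call a smooth function $g$ on $\Omega$

* *tame* if $|X^Ig|\le C_I$ for all $I$;
* *small* if $|X^Ig|\le C_I\beta_o$ on $B_o\cap\Omega$, for all $I$ and $o$;
* *flat* if every $X_mg$ is tame, and $|X^IX^o_ig|\le C_I\beta_o$ on $B_o\cap\Omega$ for all $I,i,o$;
* a *weight* if it is tame and flat, and vanishes outside the compact set $\{q\ge1\}$.

Small functions are tame and flat, and a small function times a tame one is small. Products, and fixed smooth functions, of tame flat functions are tame and flat. By (16) and (18), $\log U$ is flat, while $q$ and $v_\alpha/U$ are tame and flat.

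Define $a(y)=(\phi\star P)(y)/u(y)\in\mathcal A$ on $\Omega$. By (16),
$$|X^I(a-a_o)|\lesssim\beta_o\quad\text{on }B_o\cap\Omega.$$
So the entries of $a$ are tame and flat, and *all* their first derivatives are small. Put $Y_i=\sum_ja_{ij}(y)X_j$.

If $g$ is flat, then $Y_ig$ is small, and $X_\alpha g$ is small by (14). Moreover $X_jg$ is tame and flat, because $X_i^oX_jg=X_jX_i^og+[X^o_i,X_j]g$ and the bracket is vertical.

Call a function *negligible* if its $\mu$-integral over $\Omega$ is $O(\mathcal E)$. The balls $B_o$ cover $\Omega$, and $\mu(B_o)\lesssim U_o$. Hence a product of two small functions is negligible.

**Claim 1.** *If $\omega$ is a weight, $g$ is small and $Y\in\{Y_i,X_\alpha\}$, then $\omega\,Yg$ is negligible.*

Since $g\,Y\omega$ is a product of small functions, it suffices to treat $Y(\omega g)$. Take a tame partition of unity $(\theta_o)$ on $\Omega$ subordinate to $(B_o)$, and put $g_o=\theta_o\omega g\in C_c^\infty(B_o)$. This function and all its left-invariant derivatives are $O(\beta_o)$.

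We have $Y_ig_o=X_i^og_o+O(\beta_o^2)$ on $B_o$, and $X_\alpha g_o=\sum X_i^o\mathcal D_ig_o$ by (14). Apply (17) at $y=o$ to the kernels $g_o(o\,\cdot)$ and $(\mathcal D_ig_o)(o\,\cdot)$. This gives $|\int Yg_o\,d\mu|\lesssim\beta_o^2U_o$. Summing over $o$ proves the claim.

**Claim 2.** *If $\omega$ is a weight, $g$ is flat and $d_\alpha\ge3$, then $\omega X_\alpha g$ is negligible.*

Use (13) at each point $y$, with $a=a(y)$. The brackets there have frozen coefficients. They are related to brackets of the fields $Y_i$ by
$$[X_i^a,X_l^a]=[Y_i,Y_l]-\sum_j(Y_ia_{lj}-Y_la_{ij})X_j,\qquad [X_i^a,X_{\alpha'}]=[Y_i,X_{\alpha'}]+\sum_j(X_{\alpha'}a_{ij})X_j .$$
The functions $Y_ig$ and $X_{\alpha'}g$ are small, and each $\omega\,c(a)$ is a weight. By Claim 1, the terms containing $[Y_i,Y_l]g$ and $[Y_i,X_{\alpha'}]g$ are negligible. Thus, modulo negligible functions,
$$
\omega X_\alpha g\equiv
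\begin{cases}
-\sum\omega\,c^\alpha_{il}(a)\,(Y_ia_{lj}-Y_la_{ij})\,X_jg,&d_\alpha=2,\\[2pt]
\ \ \sum\omega\,c^\alpha_{i\alpha'}(a)\,(X_{\alpha'}a_{ij})\,X_jg,&d_\alpha\ge3 .
\end{cases}\tag{19}
$$

First let $g$ be an entry of $a$. Then $X_jg$ is small, so both right sides are negligible. Hence any weight times any vertical derivative $X_{\alpha'}a_{ij}$ is negligible.

Now let $g$ be any flat function. Then $\omega\,c^\alpha_{i\alpha'}(a)X_jg$ is a weight. So the second line of (19) is negligible by what we just proved.

**Claim 3.** *If $d_\alpha=2$, then $v_\alpha/U$ is small.*

Let $\hat\phi(w)=-\frac12\int_{\|w\|^2}^\infty\zeta$. Then $\hat\phi\in C_c^\infty$ and $\partial_m\hat\phi=w_m\phi$. Write $[z,z']_\alpha=\langle J_\alpha z,z'\rangle$ with $J_\alpha$ skew-symmetric. Since $\operatorname{tr}(a_oJ_\alpha)=0$, (11) becomes
$$G_\alpha^{a_o}=2\partial_\alpha\hat\phi-\frac12\sum_{i,j}(a_o)_{ij}\,\partial_j\big((J_\alpha z)_i\hat\phi\big).$$
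By (5), $G_\alpha^{a_o}\star1$ is therefore a sum of terms $X_i^o(G\star1)$ and $X_{\alpha'}(G\star1)$, with $G$ bounded in $C_c^\infty$. By (14) and (18), it is $O(\beta_oU_o)$ on $B_o$, together with all its derivatives. By (16), the same is true of $v_\alpha-G_\alpha^{a_o}\star1$. This proves the claim.

**Step 4: conclusion.** With the weight $\omega=\chi(q)/q$, the integrand of $T_\alpha$ equals
$$\omega\,X_\alpha\Big(\frac{v_\alpha}U\Big)+\omega\,\frac{v_\alpha}U\,X_\alpha\log U .$$
If $d_\alpha\ge3$, both terms are negligible by Claim 2. If $d_\alpha=2$, the first is negligible by Claims 3 and 1, and the second is a product of small functions. This proves (15), and with it Lemma 4 and Proposition 2. ∎

## 5. Proofs of Theorems A and B

Let $\mu=f\sigma$ be as in Lemma 1, with $M=\int f\,d\sigma>0$, and assume Case I or Case II. We let $\rho\to0$ in Proposition 2.

Fix $y\in S\setminus(\Sigma\cup\partial S)$. Translate $y$ to $0$ and choose the basis so that $\nu(y)=X_1$. Near $0$, the hypersurface is a graph $z_1=\varphi(w')$, where $\varphi$ and its horizontal partial derivatives vanish at $0$. So $\rho^{-1}\varphi\circ\delta_\rho\to0$ in $C^1_{\rm loc}$. Since $\sigma$ is $D$-homogeneous,
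$$\rho^{-D}u_\rho(y)\to f(y)\int_{\{z_1=0\}}\phi .$$
As $\phi$ is radial, $\liminf_{\rho\to0}\Theta_\rho\ge cf$ holds $\mu$-almost everywhere, with $c=c(\mathbb G)>0$.

The $\rho$-neighbourhood of $S$ lies in its Riemannian $\rho$-neighbourhood, which has volume $O_S(\rho)$. Hence a $\rho$-separated subset of $S$ has $O_S(\rho^{-D})$ points. By (8), $\int\Theta_\rho^{-1}d\mu\le C_S$ for $\rho\le1$. So the negative parts of $\log\Theta_\rho$ are uniformly integrable, and Fatou's lemma applies. We obtain
$$\int f\log f\,d\sigma\le M\log(C_0MR^{-D})+C_0\mathcal V(R)\qquad\text{for all }R>0,$$
with $C_0=C_0(\mathbb G)$.

Put $s=\sigma\{f>0\}$. By Jensen's inequality, the left side is at least $M\log(M/s)$. Choosing $R=(eC_0s)^{1/D}$ gives
$$
\int f\,d\sigma\le C\,\mathcal V\big(\sigma\{f>0\}^{1/D}\big).\tag{20}
$$

**Theorem B** is (20) in Case II, with $f=1$ and the measures of Lemma 1. ∎

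**Theorem A, 1 ⇒ 3.** We use Maz'ya's truncation argument. We may assume $f\ge0$. Let $\mathcal F(f)$ be the expression in parentheses in (4). For $i\in\mathbb Z$ put
$$f_i=\min((f-2^i)^+,2^i),\qquad s_i=\sigma\{f>2^i\}.$$
Then $\sum f_i=f$ and $\sum\mathcal F(f_i)=\mathcal F(f)$. By (20) in Case I, $2^is_{i+1}\le Cs_i^{1/D}\mathcal F(f_i)$. With $\theta=1-1/D$ and $A_i=2^is_i^\theta$, this gives
$$A_{i+1}\le CA_i^{1-\theta}\mathcal F(f_i)^\theta .$$
The sum $\sum A_i$ is finite, so Hölder's inequality yields $\sum A_i\le C\mathcal F(f)$. Finally,
$$\|f\|_{L^{1/\theta}}\le\sum\|f_i\|_{L^{1/\theta}}\le\sum A_i.$$

**3 ⇒ 1.** Suppose that a nonzero linear form $\ell$ on $V_2$ vanishes on $[W,W]$, for some hyperplane $W$. Let $S$ be a closed Euclidean ball about $0$ in the subgroup $W\oplus V_2\oplus\dots\oplus V_k$. Its normal is constant and horizontal. So $H=0$, $b=0$, and $\sigma$ is Lebesgue measure.

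Extend $\ell$ by zero on the other layers and regard it as a function on $\mathbb G$. On $S$ we have $X\ell=\frac12\ell([z,X])=0$ for $X\in W$, so $\nabla_S\ell=0$. Take bump functions $f_0$ on the interior of $S$ and $\vartheta$ on $\mathbb R$, both equal to $1$ near $0$. For $f=f_0\,\vartheta(\ell/\epsilon)$, the left side of (4) is at least $c\,\epsilon^{1-1/D}$ and the right side is $O(\epsilon)$. So (4) fails.

**1 ⇔ 2.** Condition 1 fails exactly when, for some nonzero $\ell\in V_2^*$, the two-form $\ell([\cdot,\cdot])$ on $V_1$ vanishes on a hyperplane. This means that $\ell([\cdot,\cdot])=\xi_1\wedge\xi_2$ for independent $\xi_1,\xi_2\in V_1^*$. Equivalently, $(\xi_1,\xi_2,\ell)$ defines a surjective graded homomorphism onto the Lie algebra of $\mathbb H^1$. ∎

## 6. Counterexamples

### Proof of Proposition D

Use coordinates on $\mathbb H^1$ in which the horizontal orthonormal frame is $X=\partial_x+y\partial_t$, $Y=\partial_y$. Consider the embedded annuli
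$$S_\epsilon=\{(x,\ \epsilon\sin\theta,\ \epsilon\cos\theta+\epsilon x\sin\theta):\ |x|\le1,\ \theta\in\mathbb R/2\pi\mathbb Z\}.$$
The field $X$ is tangent to $S_\epsilon$. So $\nu=\pm Y$ and $H=0$ off $\Sigma$. Moreover
$$d\sigma=|dx\wedge dt|=\epsilon\,|x\cos\theta-\sin\theta|\,dx\,d\theta,$$
so $\sigma(S_\epsilon)=c\epsilon$. The diameter stays bounded, while the Riemannian area and boundary length are $O(\epsilon)$. Hence the right sides in (1) and in Theorem B are $O(\epsilon)$. Their left side is $(c\epsilon)^{2/3}$. ∎

### Proof of Theorem C

We build a bump that bends a hypersurface, as seen from far away, by more than its own total curvature. We then repeatedly replace curvature by tiny copies of this bump. The gain comes from an indefinite quadratic term, whose analogue in $\mathbb H^1$ appears in the second variation studied in [FPV].

**Step 0: graphs.** Let $X_i,Y_i$ be the standard orthonormal horizontal frame of $\mathbb H^n$, with $[X_i,Y_i]=\partial_t$. The subgroup $\mathbb W=\{x_1=0\}=\mathbb R_y\times\mathbb H^{n-1}$ is a Carnot group of homogeneous dimension $D=2n+1$. Let $E_1,\dots,E_{2n-2}$ be the horizontal frame of $\mathbb H^{n-1}$, and put $\Delta=\partial_y^2+\sum E_i^2$.

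In the coordinates $w\exp(sX_1)$, with $w\in\mathbb W$, we have $X_1=\partial_s$ and $Y_1=\partial_y+s\partial_t$. For a graph $s=\psi(w)$ put
$$\nabla^\psi=(\partial_y+\psi\partial_t,E_1,\dots,E_{2n-2}),\qquad p=\nabla^\psi\psi .$$
Orient the graph by $\nu=(-1,p)/\sqrt{1+|p|^2}$. Then $d\sigma=\sqrt{1+|p|^2}\,dw$ and $H\,d\sigma=\mathcal M(\psi)\,dw$, where
$$\mathcal M(\psi)=\sum_{i,j}\Big(\delta_{ij}-\frac{p_ip_j}{1+|p|^2}\Big)\nabla_i^\psi p_j .$$
The linear part of $\mathcal M$ is $\Delta\psi$. Its quadratic part is $\mathcal Q(\psi)=\psi_y\psi_t+2\psi\psi_{yt}$.

For $\ell>0$ let $j_\ell\psi=(\ell^{d(I)-1}E^I\psi)_I$. Here $E^I$ runs over the words of length at most two in $\partial_y,E_i,\partial_t$, including the empty word, and $d(I)$ is the homogeneous degree. By homogeneity, $\mathcal M(\psi)=\ell^{-1}F(j_\ell\psi)$ at every point and for every $\ell$, with one smooth function $F$ satisfying $F(0)=0$. As long as the jets stay bounded, Taylor's formula gives
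$$|\mathcal M(\psi)-\Delta\psi-\mathcal Q(\psi)|\lesssim\ell^{-1}|j_\ell\psi|^3,\tag{21}$$
$$|\mathcal M(\psi+v)-\mathcal M(\psi)-\mathcal M(v)|\lesssim\ell^{-1}|j_\ell\psi|\,|j_\ell v|.\tag{22}$$

We use two classical facts about the sub-Laplacian $\Delta$; see [F] and [BLU, Ch. 5].

* There is a unique $\Gamma$, homogeneous of degree $2-D$, with $\Delta\Gamma$ equal to the unit mass at $0$. It is smooth and negative off $0$. By uniqueness it is even in $y$.
* Bounded distributional solutions of $\Delta v=0$ are constant. By Hahn–Banach, $\Delta C_c^\infty$ is therefore dense in the space of $L^1$ functions with integral zero.

Let $K=\mathbb W\cap B(0,1/2)$. Compose $\Gamma$ with a smooth convex function that is constant near $-\infty$ and is the identity on a sufficiently long interval ending at $0$. This gives a smooth $\Gamma_0$, equal to $\Gamma$ outside a compact subset of $K$, with $\Delta\Gamma_0\ge0$ and $\int\Delta\Gamma_0=1$.

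**Step 1: the bump.** *There are $a,\kappa>0$ and a smooth $\Psi$, equal to $a\Gamma$ outside a compact set, with*
$$\int_{\mathbb W}|\mathcal M(\Psi)|\le(1-\kappa)a.\tag{23}$$

Choose $\vartheta\in C_c^\infty(\{\Delta\Gamma_0>0\})$ with $\int\vartheta_y\vartheta_t\ne0$. A bump function times $\sin(m(y+t))$ works for large $m$. Let $\psi_1=\Gamma_0+\epsilon_0\vartheta$. For small $\epsilon_0$ we have $\Delta\psi_1\ge0$ and $\int\Delta\psi_1=1$.

The number $c=\int\partial_y\psi_1\,\partial_t\psi_1$ is a nonzero polynomial in $\epsilon_0$, so we can arrange $c\neq0$. After reflecting $y\mapsto-y$ if necessary, $c>0$, and still $\psi_1=\Gamma$ near infinity.

With $\ell=1+|w|$ we have $|j_\ell\psi_1|\lesssim\ell^{1-D}$. So $\mathcal Q(\psi_1)$ is integrable, and integration by parts gives $\int\mathcal Q(\psi_1)=-c$. By density, choose $\psi_2\in C_c^\infty$ with
$$\|\Delta\psi_2+\mathcal Q(\psi_1)+c\Delta\psi_1\|_{L^1}\le c/2 .$$
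For $\Psi=a\psi_1+a^2\psi_2$, (21) gives
$$\mathcal M(\Psi)=(a-ca^2)\Delta\psi_1+a^2\big(\Delta\psi_2+\mathcal Q(\psi_1)+c\Delta\psi_1\big)+O_{L^1}(a^3).$$
Hence $\int|\mathcal M(\Psi)|\le a-ca^2/2+O(a^3)$. Fixing a small $a$ proves (23).

**Step 2: local replacement.** *There is $\kappa_1=\kappa_1(n)>0$ with the following property. Let $S$ be smooth and closed, and let $x_0\in S\setminus\Sigma$ with $H(x_0)\neq0$. For all small $r$, one can modify $S$ inside $B(x_0,r)$ so that $\int|H|\,d\sigma$ decreases by at least $\kappa_1\int_{S\cap B(x_0,5r)}|H|\,d\sigma$, while the perimeter changes by $o(\sigma(S\cap B(x_0,r)))$.*

Choose the orientation so that $H_0=H(x_0)>0$. After a translation and a unitary rotation, $x_0=0$ and $\nu(0)=-X_1$. Near $0$, $S$ is the graph of a function $\varphi$ that vanishes at $0$ together with its horizontal derivatives.

Dilate by $1/r$. In $B(0,5)$ the hypersurface becomes the graph of $\varphi_r=r^{-1}\varphi\circ\delta_r$. On bounded sets, $\varphi_r=O(r)$ in $C^2$ and $\mathcal M(\varphi_r)=rH_0+O(r^2)$. The constants in $O(\cdot)$ may depend on $S$ and $x_0$. For small $r$, the integral of $|H|$ over $B(0,5)$ is at most $C(n)rH_0$.

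Define
$$\epsilon=\frac{rH_0}{\max\Delta\Gamma_0},\qquad a\rho^{D-1}=\epsilon,\qquad v=\varphi_r-\epsilon\Gamma_0,\qquad\Psi_\rho=\rho\,\Psi\circ\delta_{1/\rho}.$$
Since $\Psi_\rho=\epsilon\Gamma$ for $|w|\ge C\rho$, the function $v+\Psi_\rho$ equals $\varphi_r$ outside a compact subset of $K$. It tends to zero uniformly on $K$ as $r\to0$. So replacing $\varphi_r$ by $v+\Psi_\rho$ changes the hypersurface only inside $B(0,1)$. It preserves embeddedness and the diffeomorphism type.

On $K$ we have $\mathcal M(v)=rH_0-\epsilon\Delta\Gamma_0+O(r^2)$, and the main term is nonnegative. Together with (23) and scaling, this gives
$$\int_K|\mathcal M(v)|=\int_K|\mathcal M(\varphi_r)|-\epsilon+O(r^2),\qquad\int_K|\mathcal M(\Psi_\rho)|\le(1-\kappa)\epsilon .$$

Take $\ell=\rho+|w|$. On $K$,
$$|j_\ell v|=O(r/\ell),\qquad |j_\ell\Psi_\rho|=O\big((\rho/\ell)^{D-1}\big).$$
Both are bounded, because $r/\rho\to0$. So the error in (22) has integral
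$$O\Big(r\rho^{D-1}\int_K\ell^{-D-1}\,dw\Big)=O(r\rho^{D-2})=o(r).$$
Therefore $\int|H|\,d\sigma$ decreases by at least $\kappa\epsilon/2$ for small $r$. This is a fixed multiple of $rH_0$, as required.

The slope $p$ of the new graph is bounded on $K$ and tends to zero off the origin. Hence the perimeter changes by $o(1)$ in the dilated picture, where the perimeter in $B(0,1)$ is bounded below. This proves Step 2.

**Step 3: iteration.** Fix $\varepsilon>0$. For each $x_0$ as in Step 2, choose an admissible radius $r<\varepsilon$ for which the perimeter changes by at most $\varepsilon\,\sigma(S\cap B(x_0,r))$. By the $5r$-covering lemma, there are finitely many disjoint such balls whose fivefold enlargements carry at least half of the finite measure $|H|\sigma$.

Perform the replacement in each of them. Then $\int|H|\,d\sigma$ is multiplied by at most $1-\kappa_1/2$. The perimeter changes by at most $\varepsilon\sigma(S)$, and the hypersurface moves by at most $2\varepsilon$ in Hausdorff distance. The new hypersurface is again smooth, closed and embedded. Repeating this $i$ times with $\varepsilon=i^{-2}$ gives $S_i$. ∎

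All modifications take place away from characteristic points, so they preserve the condition $H\in L^1(A)$. Starting from a Euclidean sphere centred at the origin, we obtain counterexamples to (2).
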